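\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\J}{\mathbb{J}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\pf}{\noindent{\it Proof.~}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}{Remark}

\title{The Solvability Threshold\\ for the Prescribed Jacobian Equation\\ in Heisenberg Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how regular a positive density on a Heisenberg group has to be in order to be, locally, the Jacobian of a sense-preserving contact map. Two bounded horizontal derivatives give a bi-Lipschitz solution. With any less regularity, measured by a modulus of continuity or by a Lebesgue exponent, a generic density admits no solution of horizontal Sobolev class $W^{1,2n+1}$ on any open set. In particular, the Dacorogna--Moser theorem fails, even for an explicit density of class $C^{1,s}$ for all $s<1$. We also show that the Dirichlet problem has at most one solution, and may have none for smooth data with the correct mass. The proofs read the Piola identity as a linear transport equation whose velocity is determined by the density.
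\end{abstract}

\section{Introduction}

Maps with prescribed Jacobian are used to classify volume forms \cite{Mo}, to compare separated nets \cite{BK,McM} and to study conformal deformations of metric spaces \cite{Au}. In Euclidean space the basic theory is due to {\sc J. Moser} \cite{Mo} and to {\sc B. Dacorogna} and {\sc J. Moser} \cite{DM}. Every positive H\"older continuous density is locally the Jacobian of a diffeomorphism, and the boundary values can be prescribed as soon as the total mass is correct. The Heisenberg groups are the simplest non-commutative spaces in which the same question can be asked. There, the known results concern rough counterexamples \cite{DKLL} and Jacobians prescribed up to a bounded factor \cite{Au}. To our knowledge it has remained open whether the Dacorogna--Moser theorem holds in these groups and, if not, which regularity of the density replaces H\"older continuity.

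\smallskip

We answer both questions. Let $n\ge1$ and $N=2n+1$. The group $\Hn$ is $\R^N$, with points $\xi=(z,t)=(x,y,t)\in\R^n\times\R^n\times\R$ and the product
$$(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+x\cdot y').$$
We use the left-invariant vector fields and the contact form
$$X_j=\partial_{x_j},\qquad Y_j=\partial_{y_j}+x_j\partial_t,\qquad T=\partial_t,\qquad \alpha=dt-x\cdot dy.$$
With $\nabla_H=(Z_1,\dots,Z_{2n})=(X_1,\dots,X_n,Y_1,\dots,Y_n)$ we have
$$[Z_i,Z_k]=\J_{ik}T,\qquad \J=\begin{pmatrix}0&I\\-I&0\end{pmatrix}.$$
Balls and Lipschitz maps refer to the Carnot--Carath\'eodory distance, and $W^{1,p}_H$ is the space of $u\in L^p$ with $\nabla_Hu\in L^p$. The spaces $C^{k,s}$ and $W^{k,p}$ are the Euclidean ones.

Let $\Omega\subset\Hn$ be open. We call $F=(a,b,c):\Omega\to\R^n\times\R^n\times\R$ a \emph{contact map} if $\Phi=(a,b)\in W^{1,N}_{H,\loc}(\Omega)$, $c\in L^1_\loc(\Omega)$ and
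\begin{equation}\label{contact}
Z_ic=a\cdot Z_ib\quad\mbox{in }{\cal D}'(\Omega),\qquad i=1,\dots,2n.
\end{equation}
This class contains all Lipschitz and all quasiconformal maps \cite{Pa,KR}. Its elements need not be injective or continuous. The matrix $A=D_H\Phi=(Z_i\Phi^k)_{k,i}$ satisfies $A^T\J A=\lambda_F\J$ for a scalar function $\lambda_F$, see Lemma \ref{L_Piola}. The Jacobian of $F$, that is, the determinant of its Pansu differential, is $\Jac F=\lambda_F^{n+1}$. By a \emph{density} we mean a positive measurable function $f$ such that $f$ and $1/f$ are locally bounded. Our problem is to find a contact map with
\begin{equation}\label{P}
\Jac F=f,\qquad \lambda_F>0\qquad\mbox{a.e. in }\Omega.
\end{equation}

\begin{rmk}
For even $n$ the condition $\lambda_F>0$ follows from $\Jac F=f$. For odd $n$ it is the usual requirement that $F$ be sense-preserving \cite{KR}. In $\mathbb{H}^1$, problem \eqref{P} is simply $\det D_H\Phi=\sqrt f$. For odd $n$ we make no claim about maps whose factor $\lambda_F$ changes sign.
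\end{rmk}

The first two theorems locate the threshold for local solvability.

\begin{thm}\label{T_exist}
Let $f$ be a density such that all $Z_if$ and $Z_iZ_kf$ are bounded near a point $\xi_0$. Then \eqref{P} has a bi-Lipschitz solution in a ball centred at $\xi_0$.
\end{thm}

\begin{thm}\label{T_generic}
Let $Q\subset\R^N$ be a bounded open cube. Let $\X$ be a Banach space, continuously embedded in $C(\overline Q)$, which contains $C^\infty(\overline Q)$ as a dense subspace. Assume that one of the following holds for all $u\in C^\infty(\overline Q)$:
\begin{enumerate}
\item[(a)] $\|u\|_\X\le C\|u\|_{C^{1,\omega}}$, where $\omega$ is a concave modulus of continuity such that $\omega(r)/r\to\infty$ as $r\to0$;
\item[(b)] $\|u\|_\X\le C\|u\|_{W^{2,q}}$, where $1\le q<\infty$.
\end{enumerate}
Then, for all $f$ in a dense $G_\delta$ subset of $\X_+=\{f\in\X:\min f>0\}$, problem \eqref{P} has no solution in any nonempty open subset of $Q$.
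\end{thm}

Theorem \ref{T_generic} applies to $C^0$, to $C^1$, to the closure of the smooth functions in any $C^{0,s}$ or $C^{1,s}$ with $s<1$, and to $W^{2,q}$ with $N/2<q<\infty$. For densities depending on one horizontal variable we can say exactly when a solution exists.

\begin{thm}\label{T_one}
Let $f=f(x_1)$ be a density on $S=I\times\R^{2n}$, where $I$ is an open interval.
\begin{enumerate}
\item[(i)] Let $N\le p\le\infty$. Problem \eqref{P} has a solution with $\Phi\in W^{1,p}_H$ in some nonempty open subset of $S$ if and only if $f\in W^{2,p}$ on some open subinterval of $I$.
\item[(ii)] Problem \eqref{P} has a bi-Lipschitz solution near $\xi_0\in S$ if and only if $f$ is of class $C^{1,1}$ near $\xi_0$.
\end{enumerate}
In particular, the density
\begin{equation}\label{W}
f=1+\sum_{k\ge1}4^{-k}\cos(2^kx_1),
\end{equation}
which is of class $C^{1,s}$ for every $s<1$, admits no solution in any nonempty open set.
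\end{thm}

The last result concerns the Dirichlet problem. In Euclidean space of dimension at least two, its solutions can be composed with any compactly supported volume-preserving diffeomorphism. Here there is no freedom at all.

\begin{thm}\label{T_Dir}
\begin{enumerate}
\item[(i)] Let $f$ be any density on $\Omega$. Two solutions of \eqref{P} which agree outside a compact subset of $\Omega$ agree a.e.\ in $\Omega$.
\item[(ii)] There are smooth densities $f$ on $\Hn$, arbitrarily close to $1$ in $C^\infty$, with $f-1$ supported in the unit ball and $\int(f-1)=0$, for which \eqref{P} has no solution in $\Hn$ equal to the identity outside a compact set.
\end{enumerate}
\end{thm}

All four theorems come from a reformulation of \eqref{P}. Introduce
$$\lambda=f^{1/(n+1)},\qquad h=1/\lambda,\qquad \{u,v\}=\sum_{j=1}^n(X_ju\,Y_jv-Y_ju\,X_jv).$$
We shall see that every solution of \eqref{P} satisfies
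\begin{subequations}\label{S}
\begin{align}
&\int_\Omega\lambda^n\{\eta,\Phi^i\}\,d\xi=0\quad\mbox{for all }\eta\in C_c^\infty(\Omega),\label{S1}\\
&\{\Phi^i,\Phi^k\}=\lambda\J_{ik}\quad\mbox{a.e. in }\Omega,\label{S2}
\end{align}
\end{subequations}
for $i,k=1,\dots,2n$. Equation \eqref{S1} is the Piola identity. In Euclidean space this identity holds for every map and says nothing about the density. In $\Hn$ it is a \emph{linear} first order equation for $\Phi$, whose coefficients depend on $f$ alone. For smooth $f$ it states that $\Phi$ is constant along the trajectories of the Reeb field of the form $\lambda\alpha$. This field contains one derivative of $f$, so the deformation of its flow is governed by two derivatives of $f$. The solution inherits this deformation, and no choice of $F$ can compensate for it.

\medskip

Let us recall the closest earlier results.

\medskip

\noindent{\bf Euclidean spaces.} Besides \cite{Mo,DM}, H\"older densities were treated by {\sc T. Rivi\`ere} and {\sc D. Ye} \cite{RY} and by {\sc C. McMullen} \cite{McM}. {\sc D. Burago} and {\sc B. Kleiner} \cite{BK}, and independently \cite{McM}, found continuous densities which are not Jacobians of bi-Lipschitz maps. Such densities are generic, see {\sc R. Viera} \cite{Vi}. However, every positive continuous density has local solutions in $W^{1,p}$ for all $p<\infty$, by the estimates of {\sc L. Caffarelli} \cite{Ca}. Theorem \ref{T_generic} therefore has no Euclidean counterpart, already for $\X=C^0$.

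\medskip

\noindent{\bf Heisenberg groups.} For smooth $f$, local solvability is the classical Darboux theorem for the form $\lambda\alpha$, see \cite{Ge}. {\sc A. Kor\'anyi} and {\sc H. M. Reimann} \cite{KR} constructed quasiconformal flows from potentials with bounded second horizontal derivatives. The proof of Theorem \ref{T_exist} combines these two ideas. {\sc A. D. Austin} \cite{Au} used such flows to obtain Jacobians comparable to exponentials of logarithmic potentials. On the negative side, {\sc T. Dymarz}, {\sc M. Kelly}, {\sc S. Li} and {\sc A. Lukyanenko} \cite{DKLL} carried the construction of \cite{BK} over to Carnot groups. It excludes bi-Lipschitz solutions for certain rough densities, but it does not address H\"older densities or Sobolev solutions. That volume-preserving contact maps of class $C^2$ commute with vertical translations is well known, see for instance \cite{Bu}.

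The Piola identity on Heisenberg and Carnot groups is due to {\sc N. S. Dairbekov} \cite{Da} and {\sc S. K. Vodop'yanov} \cite{Vo}. It is also a case of the pullback theorems of {\sc B. Kleiner}, {\sc S. M\"uller} and {\sc X. Xie} \cite{KMX1,KMX2}. We include a short proof in the form we need. Finally, the idea of destroying Sobolev regularity by strong stretching in small regions is familiar from linear transport equations \cite{ACM,Ja}.

\medskip

After the preliminary Section \ref{Sec2}, where we derive system \eqref{S} and prove its stability, the argument has two parts.

\smallskip

\noindent{\bf Part I.} In Section \ref{Sec3} we construct solutions for smooth densities along the Reeb flow, with bounds that involve only two horizontal derivatives. A passage to the limit gives Theorem \ref{T_exist}.

\smallskip

\noindent{\bf Part II.} In Sections \ref{Sec4}, \ref{Sec5} and \ref{Sec6} we use system \eqref{S} as an obstruction, and prove Theorems \ref{T_generic}, \ref{T_one} and \ref{T_Dir}, respectively.

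\section{Preliminary observations}\label{Sec2}

We write $\tau_s(z,t)=(z,t+s)$, and $|A|$ for the operator norm of a matrix. The translations $\tau_s$ commute with the fields $Z_i$. We use the following standard facts \cite{Je,GN}. Smooth functions are dense in $W^{1,p}_H$ for $p<\infty$. The Poincar\'e inequality holds on balls. The embedding $W^{1,p}_H\subset L^p$ is locally compact. If $u\in L^1_\loc$ and $\nabla_Hu\in L^p_\loc$ with $1\le p<N+1$, then $u\in L^{p^*}_\loc$, where $1/p^*=1/p-1/(N+1)$.

\begin{lemma}\label{L_Piola}
Let $F$ be a contact map in $\Omega$. Then $A^T\J A=\lambda_F\J$ a.e.\ for some $\lambda_F\in L^{N/2}_\loc(\Omega)$, and every component $u$ of $\Phi$ satisfies
\begin{equation}\label{Piola}
\int_\Omega\lambda_F^n\{\eta,u\}\,d\xi=0\qquad\mbox{for all }\eta\in C_c^\infty(\Omega).
\end{equation}
\end{lemma}

\pf All norms below are taken over a fixed compact subset of $\Omega$.

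\smallskip

\noindent{\it Vertical increments.} Set $\Delta_su=u\circ\tau_s-u$. For $s>0$, the point $\tau_s\xi$ is reached from $\xi$ by following $X_1,Y_1,-X_1,-Y_1$, each for time $\sqrt s$. For $s<0$ we use the reversed path. Denote this path by $\gamma_\xi$. The flows of the $Z_i$ are right translations and preserve Lebesgue measure. Hence, for a.e.\ $\xi$, the map $F$ is absolutely continuous along $\gamma_\xi$, and $dc=a\cdot db$ along it. With $\ell_s(\xi)=\int_{\gamma_\xi}|A|$ we get
$$|\Delta_s\Phi|\le\ell_s,\qquad|\Delta_sc-a\cdot\Delta_sb|\le\ell_s^2,\qquad\|\ell_s\|_{L^N}\le C|s|^{1/2}.$$
In $\Delta_s\Phi$, opposite sides of the path contribute integrals of the same derivative of $\Phi$ with opposite signs. Since right translations are continuous in $L^N$, it follows that
\begin{equation}\label{incr}
\|\Delta_s\Phi\|_{L^N}=o(|s|^{1/2}),\qquad\|\Delta_sc-a\cdot\Delta_sb\|_{L^{N/2}}\le C|s|.
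\end{equation}

\noindent{\it Regularization.} We mollify in $t$ only. Fix $\kappa\in C_c^\infty(-1,1)$ with integral one, and put
$$F_\ep=\int F\circ\tau_{\ep^2s}\,\kappa(s)\,ds,\qquad\beta_\ep=dc_\ep-a_\ep\cdot db_\ep.$$
Then $\Phi_\ep\in W^{1,N}_\loc$, and $A_\ep=D_H\Phi_\ep\to A$ in $L^N$. Using \eqref{contact} we compute
\begin{align*}
T\Phi_\ep&=-\ep^{-2}\int\Delta_{\ep^2s}\Phi\;\kappa'(s)\,ds,\\
\beta_\ep(Z_i)&=\int(a\circ\tau_{\ep^2s}-a_\ep)\cdot(Z_ib)\circ\tau_{\ep^2s}\;\kappa(s)\,ds,\\
\beta_\ep(T)&=-\ep^{-2}\int(\Delta_{\ep^2s}c-a\cdot\Delta_{\ep^2s}b)\,\kappa'(s)\,ds+(a-a_\ep)\cdot Tb_\ep.
\end{align*}
Therefore \eqref{incr} gives
\begin{equation}\label{beta}
\ep\|T\Phi_\ep\|_{L^N}\to0,\qquad\|\beta_\ep(Z_i)\|_{L^{N/2}}\le C\ep,\qquad\|\beta_\ep(T)\|_{L^{N/2}}\le C.
\end{equation}
Evaluating $d\beta_\ep=-\sum_jda_{\ep,j}\wedge db_{\ep,j}$ on the pair $(Z_i,Z_k)$, we obtain
$$\J_{ik}\,\beta_\ep(T)=(A_\ep^T\J A_\ep)_{ik}+Z_i\beta_\ep(Z_k)-Z_k\beta_\ep(Z_i).$$
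The last two terms tend to zero in ${\cal D}'$. Thus $\beta_\ep(T)$ converges weakly in $L^{N/2}$ to a function $\lambda_F$, and $A^T\J A=\lambda_F\J$.

\smallskip

\noindent{\it The identity.} The form $du_\ep\wedge(d\beta_\ep)^n$ vanishes, because it is the pullback by $\Phi_\ep$ of a $(2n+1)$-form on $\R^{2n}$. The form $du_\ep\wedge(d\beta_\ep)^{n-1}$ is closed and belongs to $L^{N/(2n-1)}$, while $\beta_\ep$ and $d\beta_\ep$ belong to the dual space $L^{N/2}$. We may therefore integrate by parts and get
$$\int_\Omega d\eta\wedge du_\ep\wedge\beta_\ep\wedge(d\beta_\ep)^{n-1}=0.$$
Expand the integrand in the frame $(Z_1,\dots,Z_{2n},T)$. Each term in which $T$ is not the argument of $\beta_\ep$ is bounded by
$$C\max_i|\beta_\ep(Z_i)|\,\big(|A_\ep|+|T\Phi_\ep|\big)\,|A_\ep|^{2n-2},$$
which tends to zero in $L^1$ by \eqref{beta}. The remaining term is, up to sign, $\beta_\ep(T)$ times
$$\big(d\eta\wedge du_\ep\wedge(d\beta_\ep)^{n-1}\big)(Z_1,\dots,Z_{2n}).$$
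On horizontal vectors $d\beta_\ep$ converges to $-\lambda_F\sum_jdx_j\wedge dy_j$. So this factor converges strongly in $L^{N/(2n-1)}$ to $\pm(n-1)!\,\lambda_F^{n-1}\{\eta,u\}$, and \eqref{Piola} follows. $\Box$

\bigskip

We now add the equation for the last component of $F$.

\begin{lemma}\label{L_system}
Let $F$ solve \eqref{P}. Then $\Phi$ solves \eqref{S}, and
\begin{equation}\label{eq_c}
\int_\Omega\lambda^n\{\eta,c\}\,d\xi=-n\int_\Omega\lambda^{n+1}\eta\,d\xi.
\end{equation}
Moreover, $\Phi\in L^{12}_\loc$, $\nabla_Hc\in L^{12/5}_\loc$ and $c\in L^6_\loc$. Equations \eqref{S1} and \eqref{eq_c} hold for all compactly supported $\eta\in W^{1,2}_H(\Omega)$.
\end{lemma}

\pf We have $\lambda_F=\lambda>0$, so \eqref{S1} is \eqref{Piola}. The relation $A^T\J A=\lambda\J$ is equivalent to $A\J A^T=\lambda\J$, which is \eqref{S2}. The Sobolev embedding gives $\Phi\in L^{N(N+1)}_\loc$. By \eqref{contact}, $\nabla_Hc\in L^{N(N+1)/(N+2)}_\loc$, and then $c\in L^{N(N+1)/2}_\loc$. Since $N\ge3$, the stated integrability follows. Finally,
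$$\{\eta,c\}=\sum_ja_j\{\eta,b_j\}=\sum_j\{\eta a_j,b_j\}-n\lambda\eta.$$
By density, \eqref{S1} extends to compactly supported test functions in $W^{1,2}_H$. Applying it with $\eta a_j$ gives \eqref{eq_c}, which extends in the same way. $\Box$

\bigskip

Suppose now that $f$ is smooth, and define the vector field
\begin{equation}\label{V}
V_hu=h\,Tu+\{u,h\},\qquad\mbox{that is,}\qquad V_h=hT+\sum_j(Y_jh\,X_j-X_jh\,Y_j).
\end{equation}
Cartan's formula gives ${\cal L}_{V_h}\alpha=(Th)\alpha$, and $V_hh=hTh$. Hence
\begin{equation}\label{Reeb}
(\lambda\alpha)(V_h)=1,\qquad{\cal L}_{V_h}(\lambda\alpha)=0.
\end{equation}
These two properties characterize $V_h$ as the Reeb field of $\lambda\alpha$. We denote its flow by $\varphi_s$.

\begin{lemma}\label{L_transport}
Let $f$ be smooth. Then \eqref{S1} is equivalent to $V_h\Phi=0$ in ${\cal D}'(\Omega)$. In this case $\Phi(\varphi_s\xi)=\Phi(\xi)$ for each $s$ and a.e.\ $\xi$ whose trajectory stays in $\Omega$ up to time $s$. If $F$ solves \eqref{P}, then in the same sense
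\begin{equation}\label{conj}
F\circ\varphi_s=\tau_s\circ F.
\end{equation}
\end{lemma}

\pf Integration by parts and $[X_j,Y_j]=T$ give
$$\int\lambda^n\{\eta,u\}\,d\xi=-\big\langle n\lambda^nTu+\{\lambda^n,u\},\eta\big\rangle=-n\big\langle V_hu,\lambda^{n+1}\eta\big\rangle.$$
So \eqref{S1} reads $V_h\Phi=0$, and \eqref{eq_c} reads $V_hc=1$. The field $V_h$ is smooth and nowhere zero. The remaining claims follow by straightening it locally. $\Box$

\bigskip

System \eqref{S} is sequentially stable under uniform convergence of the densities.

\begin{lemma}\label{L_stab}
Let $B$ be a ball, and let $\lambda_m\to\lambda$ uniformly on $B$, all these functions being bounded and positive. Let $\Phi_m\in W^{1,N}_{H,\loc}(B)$ solve \eqref{S} with $\lambda_m$, and assume that $\|D_H\Phi_m\|_{L^N(B)}\le M$. Then, after subtracting constants and extracting a subsequence, $\Phi_m$ converges in $L^N_\loc(B)$ to a solution $\Phi$ of \eqref{S} with $\|D_H\Phi\|_{L^N(B)}\le M$.
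\end{lemma}

\pf By the Poincar\'e inequality and compactness, we may assume that $\Phi_m\to\Phi$ in $L^N_\loc$ and $D_H\Phi_m\rightharpoonup D_H\Phi$ in $L^N$. Equation \eqref{S1} passes to the limit. Testing it with $\eta\Phi_m^i$, we find
$$\J_{ik}\int\lambda_m^{n+1}\eta\,d\xi=\int\lambda_m^n\eta\,\{\Phi_m^i,\Phi_m^k\}\,d\xi=-\int\lambda_m^n\Phi_m^i\{\eta,\Phi_m^k\}\,d\xi.$$
The last integral is a product of a strongly and a weakly convergent sequence. Its limit, with the minus sign, equals $\int\lambda^n\eta\{\Phi^i,\Phi^k\}\,d\xi$, by \eqref{S1} for $\Phi$. This proves \eqref{S2}. $\Box$

\section{Existence of local solutions}\label{Sec3}

In this section we prove Theorem \ref{T_exist}. After a left translation we may take $\xi_0=0$. The main point is the following version of the Darboux theorem with uniform bounds.

\begin{prop}\label{P_Darboux}
Let $U$ be a neighbourhood of the origin, and let $h\in C^\infty(U)$ satisfy
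\begin{equation}\label{hM}
M^{-1}\le h\le M,\qquad|Z_ih|+|Z_iZ_kh|\le M.
\end{equation}
There are $\rho,L>0$, depending only on $n$, $U$ and $M$, and a smooth $L$-bi-Lipschitz embedding $F:B(0,\rho)\to\Hn$ such that $F(0)=0$ and $F^*\alpha=\alpha/h$.
\end{prop}

The proof of Theorem \ref{T_exist} has three steps:
\begin{enumerate}
\item[Step 1.] Construction of the inverse of $F$ along the trajectories of $V_h$.
\item[Step 2.] Uniform bounds, which complete the proof of Proposition \ref{P_Darboux}.
\item[Step 3.] Passage to the limit in a regularization of the density.
\end{enumerate}
Constants in Steps 1 and 2 depend only on $n$, $U$ and $M$.

\subsection{Proof of Theorem \ref{T_exist} -- Step 1}

Since $Th=[X_1,Y_1]h$, the Euclidean gradient of $h$ is bounded by $C$ near the origin. By \eqref{V}, in a fixed neighbourhood $U_0$ of the origin we have
\begin{equation}\label{transv}
|V_h|\le C,\qquad V_ht=h-\sum_jx_jX_jh\ge\frac1{2M}.
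\end{equation}
On the hyperplane $\{t=0\}$ the form $\alpha/h$ restricts to $-x\cdot dy/h(z,0)$. Consider the map
$$\Theta(x,y)=\Big(\frac{x}{h(z,0)},\,y\Big).$$
It pulls back $-x\cdot dy$ to this restriction. Its differential at the origin is diagonal, with entries $1/h(0)$ and $1$, and $|D\Theta(z)-D\Theta(0)|\le C|z|$. Hence $\Theta$ has a smooth inverse on $\{|z|<\delta\}$, with $\Theta^{-1}(0)=0$ and $|D\Theta^{-1}|\le C$. We decrease $\delta$ so that the trajectories issued from $(\Theta^{-1}z,0)$, $|z|<\delta$, stay in $U_0$ for $|s|\le2\delta$. Define
$$G(z,s)=\varphi_s(\Theta^{-1}z,0)\qquad\mbox{on }D=\{|z|<\delta,\ |s|<\delta\}.$$
By \eqref{Reeb} and the choice of $\Theta$,
\begin{equation}\label{G}
G^*(\alpha/h)=ds-x\cdot dy=\alpha.
\end{equation}
In particular, $G$ is a local diffeomorphism. It is also injective. Indeed, if $G(z,s)=G(z',s')$, then the trajectory from $(\Theta^{-1}z,0)$ lies in $\{t=0\}$ at time $s-s'$. By \eqref{transv} this forces $s=s'$, and then $z=z'$.

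\subsection{Proof of Theorem \ref{T_exist} -- Step 2}

For a smooth map $\Psi$ preserving $\ker\alpha$, let $D_H\Psi$ be the matrix of its differential on horizontal vectors. The $z$-component of the flow satisfies $\dot z=\J\nabla_Hh(\varphi_s)$. Differentiating in the horizontal directions, we get
\begin{equation}\label{lin}
\frac d{ds}D_H\varphi_s=\big(D_H(\J\nabla_Hh)\big)(\varphi_s)\;D_H\varphi_s.
\end{equation}
Only second horizontal derivatives of $h$ appear here, so $|D_H\varphi_s|\le e^{C|s|}$. On $\{s=0\}$ the full differential of $G$ is bounded, by \eqref{transv} and the bound on $D\Theta^{-1}$. Since $G\circ\tau_s=\varphi_s\circ G$, we conclude that $|D_HG|\le C$ in $D$.

Taking the exterior derivative of \eqref{G} gives $(D_HG)^T\J D_HG=(h\circ G)\J$. Thus $|(D_HG)^{-1}|\le C$ as well. Consequently, there is $L\ge1$ such that $G$ multiplies the length of every horizontal curve by a factor between $1/L$ and $L$.

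Choose $R$ such that $\overline{B(0,R)}\subset D$. A horizontal curve from the origin of length less than $R/L$ can be lifted through $G$, because its lift cannot leave $B(0,R)$. So $F=G^{-1}$ is defined on $B(0,R/L)$. Put $\rho=R/(3L)$. Geodesics between points of $B(0,\rho)$ stay in $B(0,R/L)$. Therefore $F$ is $L$-Lipschitz on $B(0,\rho)$, with values in $B(0,R/3)$. For the same reason, $G$ is $L$-Lipschitz on $B(0,R/3)$. Together with \eqref{G}, this proves Proposition \ref{P_Darboux}. $\Box$

\subsection{Proof of Theorem \ref{T_exist} -- Step 3}

Let $f$ be as in Theorem \ref{T_exist}. Then $h=f^{-1/(n+1)}$ satisfies \eqref{hM} a.e.\ near the origin. Its Euclidean gradient is bounded, so it is continuous. Let
$$h_m(\xi)=\int h(\xi'\xi)\,\kappa_m(\xi')\,d\xi',$$
where $\kappa_m\ge0$ is a smooth approximate identity. Left translations commute with the $Z_i$. Hence the $h_m$ satisfy \eqref{hM} in a fixed neighbourhood of the origin, and they converge uniformly to $h$ there.

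Proposition \ref{P_Darboux} provides $L$-bi-Lipschitz maps $F_m$ on a fixed ball, with $F_m(0)=0$ and $\lambda_{F_m}=1/h_m$. A subsequence converges uniformly to an $L$-bi-Lipschitz map $F$, which is a contact map. By Lemmas \ref{L_system} and \ref{L_stab}, its part $\Phi$ satisfies \eqref{S2}. This means that $\lambda_F=\lambda$, and Theorem \ref{T_exist} is proved. $\Box$

\section{Non-existence for generic densities}\label{Sec4}

This section is devoted to Theorem \ref{T_generic}. We perturb a smooth density so that its Reeb flow is hyperbolic in thin vertical tubes. The perturbation is small in $\X$, but it makes every solution large in $W^{1,3}_H$.

\subsection{Stretching in one tube}

\begin{prop}\label{P_tube}
Let $0<r,\delta\le1$, $K\ge1$, $Kr\le1/4$ and $|z^0|_\infty\le1$. On the tube $P=\{|z-z^0|_\infty<r,\ |t|<3\delta\}$, let
$$h=1+K(x_1-x_1^0)(y_1-y_1^0).$$
If $\Phi\in W^{1,N}_H(P)$ satisfies $V_h\Phi=0$ and $A^T\J A=\J/h$, then
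\begin{equation}\label{tube}
\int_P|A|^3\,d\xi\ge\delta\,r^{2n}e^{K\delta/2}.
\end{equation}
\end{prop}

\pf In $P$ the flow of $V_h$ is given by
$$\dot x_1=K(x_1-x_1^0),\qquad\dot y_1=-K(y_1-y_1^0),\qquad\dot t=1-Kx_1^0(y_1-y_1^0),$$
and the other coordinates are constant. It preserves Lebesgue measure, and $|\dot t-1|\le1/4$. The set
$$\Sigma=\{\xi\in P:\ |x_1-x_1^0|<re^{-K\delta},\ |t|<\delta\},\qquad|\Sigma|=2\delta(2r)^{2n}e^{-K\delta},$$
therefore stays in $P$ for $0\le s\le\delta$. On it, $|D_H\varphi_\delta|=e^{K\delta}$.

By Lemma \ref{L_transport} and the chain rule, $A=(A\circ\varphi_\delta)\,D_H\varphi_\delta$ a.e.\ in $\Sigma$. The relation $A^T\J A=\J/h$ gives $|A^{-1}|=h|A|\le2|A|$. Hence
$$e^{K\delta}\le2\,|A|\,|A\circ\varphi_\delta|\qquad\mbox{a.e. in }\Sigma.$$
We raise this inequality to the power $3/2$, integrate over $\Sigma$ and apply the Cauchy--Schwarz inequality. The result is $e^{3K\delta/2}|\Sigma|\le2^{3/2}\int_P|A|^3$, which implies \eqref{tube}. $\Box$

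\subsection{Perturbation of a smooth density}

For a ball $B$ with $\overline B\subset Q$ and $M\in\mathbb N$, let $E_{B,M}$ be the set of all $f\in\X_+$ for which \eqref{S} has a solution in $B$ with $\|D_H\Phi\|_{L^N(B)}\le M$. By Lemma \ref{L_stab}, this set is closed in $\X_+$.

\begin{lemma}\label{L_dense}
Every positive $f_0\in C^\infty(\overline Q)$ is a limit in $\X$ of densities from $\X_+\setminus E_{B,M}$.
\end{lemma}

\pf Let $\lambda_0=f_0^{1/(n+1)}$. Proposition \ref{P_Darboux} and a left translation give a smooth diffeomorphism $\Psi$, from an open subset of $B$ onto a neighbourhood of the origin, such that $\Psi^*\alpha=\lambda_0\alpha$. Fix $\delta\le1/8$ such that this neighbourhood contains $Q_0=[-4\delta,4\delta]^N$. Constants below may depend on $f_0,\Psi,\delta,M$, but not on the parameters $K,r,m$ introduced next.

Take $\chi\in C_c^\infty((-2,2)^{2n})$ equal to $1$ on $[-1,1]^{2n}$, and $\zeta\in C_c^\infty(-4\delta,4\delta)$ equal to $1$ on $[-3\delta,3\delta]$, both with values in $[0,1]$. Let $K\ge1$, $0<r<\delta$ and $Kr\le1/4$. Choose points $z^1,\dots,z^m\in[-\delta,\delta]^{2n}$ with $|z^\nu-z^{\nu'}|_\infty\ge4r$ for $\nu\ne\nu'$. Define
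$$\tilde h=1+K\zeta(t)\sum_{\nu=1}^m\chi\Big(\frac{z-z^\nu}{r}\Big)(x_1-x_1^\nu)(y_1-y_1^\nu),\qquad f=f_0\,(\tilde h\circ\Psi)^{-(n+1)},$$
with $f=f_0$ outside $\Psi^{-1}(Q_0)$. Then $|\tilde h-1|\le1/8$, the density $f$ is smooth, and
\begin{equation}\label{small}
|D^j(f-f_0)|\le CKr^{2-j}\quad(j=0,1,2),\qquad|\{f\ne f_0\}|\le Cmr^{2n}.
\end{equation}

Suppose that $f\in E_{B,M}$, and let $\Phi$ be the corresponding solution of \eqref{S}. We have $\lambda\alpha=\Psi^*(\alpha/\tilde h)$. So $\Psi$ maps the Reeb field of $\lambda\alpha$ to $V_{\tilde h}$. By Lemma \ref{L_transport} and the chain rule, $\tilde\Phi=\Phi\circ\Psi^{-1}$ and $\tilde A=D_H\tilde\Phi$ satisfy
$$V_{\tilde h}\tilde\Phi=0,\qquad\tilde A^T\J\tilde A=\J/\tilde h,\qquad\int_{Q_0}|\tilde A|^3\,d\xi\le C.$$
Proposition \ref{P_tube} applies in each of the $m$ disjoint tubes around the points $z^\nu$. Summing over them, we obtain the necessary condition
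\begin{equation}\label{nec}
m\,r^{2n}e^{K\delta/2}\le C.
\end{equation}
It remains to violate \eqref{nec} while letting $f\to f_0$ in $\X$.

\smallskip

\noindent{\bf Case (a).} We fill the cube with tubes, so that $m\ge(\delta/2r)^{2n}$. We fix $K$ so large that \eqref{nec} fails for every admissible $r$. By \eqref{small} and the concavity of $\omega$,
$$|D(f-f_0)(\xi)-D(f-f_0)(\xi')|\le CK\min\{r,|\xi-\xi'|\}\le CK\frac r{\omega(r)}\,\omega(|\xi-\xi'|).$$
Hence $f\to f_0$ in $C^{1,\omega}$ as $r\to0$.

\smallskip

\noindent{\bf Case (b).} We take $m=1$ and $K=r^{-1/(2q)}$. Then \eqref{nec} fails for all small $r$, while \eqref{small} gives $\|f-f_0\|_{W^{2,q}}\le CKr^{2n/q}\to0$. $\Box$

\subsection{End of the proof of Theorem \ref{T_generic}}

Positive smooth functions are dense in $\X_+$. By Lemma \ref{L_dense}, each closed set $E_{B,M}$ is nowhere dense. The set $\X_+$ is open in a Banach space, so it is a Baire space. Let $B$ range over the balls with rational centre and radius whose closure lies in $Q$, and let $M$ range over $\mathbb N$. The complement of the union of the sets $E_{B,M}$ is a dense $G_\delta$ subset of $\X_+$. If \eqref{P} has a solution in some nonempty open subset of $Q$, then $f$ belongs to this union, by Lemma \ref{L_system}. $\Box$

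\section{Densities depending on one variable}\label{Sec5}

Here we prove Theorem \ref{T_one}. The density is no longer smooth, so we work directly with the weak formulation \eqref{S1}.

\subsection{Necessity}

Let $F$ solve \eqref{P} in a box $I'\times W$, with $\Phi\in W^{1,p}_H$. Here $I'\subset\subset I$ is an interval, and $W$ is a bounded box in the remaining variables $w=(x_2,\dots,x_n,y,t)$. Put $g=\lambda^n$, which depends only on $x_1$. For a component $u$ of $\Phi$ and $\psi\in C_c^\infty(W)$, define
$$\mu(x_1)=\int_W\psi\,Y_1u\,dw=-\int_Wu\,Y_1\psi\,dw,\qquad k(x_1)=\int_Wu\,T\psi\,dw.$$
Since $\partial_{x_1}u=X_1u\in L^p$, both functions belong to $W^{1,p}(I')$. As $\partial_{x_1}Y_1\psi=T\psi$, we have
\begin{equation}\label{mu}
\mu'=-\int_WX_1u\,Y_1\psi\,dw-k.
\end{equation}
Take $\eta=\theta(x_1)\psi(w)$ in \eqref{S1}, with $\theta\in C_c^\infty(I')$. By \eqref{mu}, the term $j=1$ of the bracket contributes $\int g\,(\theta'\mu+\theta\mu'+\theta k)\,dx_1$. For $j\ge2$ the fields $X_j,Y_j$ act only in $w$. After integration by parts in $w$, each such term contributes $\int g\,\theta k\,dx_1$. Altogether,
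\begin{equation}\label{ODE}
\int_{I'}g\,\big((\theta\mu)'+n\theta k\big)\,dx_1=0.
\end{equation}
By density this holds for all compactly supported $\theta\in W^{1,1}(I')$.

Suppose that $\mu(x_1^0)\ne0$. Near $x_1^0$ we may replace $\theta$ by $\theta/\mu$ in \eqref{ODE}, and we obtain
$$g'=n\,g\,\frac k\mu.$$
The right-hand side is bounded, so $g$ is Lipschitz near $x_1^0$. Then the right-hand side belongs to $W^{1,p}$. Thus $g$, and with it $f$, is of class $W^{2,p}$ near $x_1^0$.

In case (i), the matrix $A$ is invertible a.e., so $Y_1\Phi\neq0$ a.e. Hence $\mu\not\equiv0$ for some $u$ and $\psi$, and $f\in W^{2,p}$ on some interval.

In case (ii) we have $p=\infty$. Let $x_1^0$ be the first coordinate of $\xi_0$, and suppose that $\mu(x_1^0)=0$ for all $u$ and $\psi$. Since $\Phi$ is continuous, it is then locally constant along the integral lines of $Y_1$ in $\{x_1=x_1^0\}$. The Lipschitz map $F$ sends these lines to horizontal curves, so $c$ is locally constant along them too. This contradicts injectivity. Therefore $f$ is of class $C^{1,1}$ near $x_1^0$.

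\subsection{Sufficiency and the example}

In case (ii) it suffices to apply Theorem \ref{T_exist}. In case (i), after a left translation, $h=h(x_1)$ is of class $W^{2,p}$ near $x_1=0$, and $h-x_1h'>0$ there. Set
$$s=\frac t{h-x_1h'},\qquad F=\Big(\frac xh,\ y+s\,h'e_1,\ s\Big).$$
Then $F\in W^{1,p}$ near the origin. Using $dt=(h-x_1h')\,ds-x_1h''s\,dx_1$, we find
$$F^*\alpha=ds-\frac1h\,x\cdot dy-\frac{x_1}h\,(h'\,ds+s\,h''\,dx_1)=\frac\alpha h.$$
So $F$ is a contact map. Taking the exterior derivative and restricting it to horizontal vectors gives $\lambda_F=1/h$.

Finally, let $f$ be given by \eqref{W}. Then $f\ge2/3$, and the series converges in $C^{1,s}$ for every $s<1$. In the sense of distributions, $f''=-\sum_k\cos(2^kx_1)$. For every $\chi\in C_c^\infty(\R)$, the rapid decay of the Fourier transform of $\chi$ gives
$$\big\langle f'',\chi\,e^{-i2^kx_1}\big\rangle\to-\frac12\int\chi\,dx_1\qquad\mbox{as }k\to\infty.$$
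By the Riemann--Lebesgue lemma, $f''$ is not integrable on any interval. Part (i) with $p=N$ shows that \eqref{P} has no local solution. $\Box$

\begin{rmk}
The proof of necessity uses only \eqref{Piola} and the invertibility of $A$. For even $n$ we have $\lambda_F^n=|\Jac F|^{n/(n+1)}$. In this case the non-existence statements of Theorem \ref{T_one} hold also for the unsigned equation $|\Jac F|=f$.
\end{rmk}

\section{The Dirichlet problem}\label{Sec6}

It remains to prove Theorem \ref{T_Dir}.

\subsection{Uniqueness}

Let $F=(\Phi,c)$ and $\bar F=(\bar\Phi,\bar c)$ solve \eqref{P} and agree outside a compact set. Let $u$ be a component of $\Phi-\bar\Phi$. It has compact support, and it satisfies \eqref{S1}, because this equation is linear. By the integrability stated in Lemma \ref{L_system}, both $u^2$ and $uc$ belong to $W^{1,2}_H$. We test the equation for $u$ with $uc$, and equation \eqref{eq_c} with $u^2$. Since $\{uc,u\}=-\frac12\{u^2,c\}$, we get
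$$0=\int_\Omega\lambda^n\{uc,u\}\,d\xi=-\frac12\int_\Omega\lambda^n\{u^2,c\}\,d\xi=\frac n2\int_\Omega f\,u^2\,d\xi.$$
Hence $\Phi=\bar\Phi$. By \eqref{contact}, the compactly supported function $c-\bar c$ has zero horizontal gradient, so it vanishes as well.

\subsection{Non-existence for smooth densities}

Take nonnegative functions $\chi_1,\chi_2\in C_c^\infty(B(0,1))$ with equal integrals. We choose them so that $\chi_1(0)>0$, the function $\chi_1$ does not depend on $z$ near the $t$-axis, and $\chi_2$ vanishes near this axis. Put $f=1+\ep(\chi_1-\chi_2)$ with small $\ep>0$. The field $V_h$ equals $T$ outside a compact set, so it is complete. On the axis $\nabla_Hh=0$. Thus the axis is a trajectory, along which $\dot t=h$. For large $R$,
$$\varphi_s(0,-R)=(0,R),\qquad\mbox{where}\quad s=\int_{-R}^R\lambda(0,t)\,dt>2R.$$
Suppose that $F$ solves \eqref{P} in $\Hn$ and is the identity outside a compact set. Choose $R$ so large that $F$ is the identity near both points $(0,\pm R)$. By \eqref{conj}, $\varphi_s\xi=\tau_s\xi$ for a.e.\ $\xi$ near $(0,-R)$. Both sides are continuous, so the equality holds at $(0,-R)$. This gives $s=2R$, a contradiction, and completes the proof of Theorem \ref{T_Dir}. $\Box$

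\end{document}
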